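\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The Gap Distribution of Directions in Some Higher Rank Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the directions in an orbit of an irreducible lattice of $PSL_2(\RR)^r$, $r\geq 2$, have Poisson local statistics. This holds for every observer, and for every CM base point as well as almost every base point.
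\end{abstract}
\maketitle

\section{Introduction}

This paper is about the local statistics of directions for lattices of higher rank. Let $\DD$ be the Poincar\'e disk of curvature $-1$, let $r\geq2$, and let $\Gamma$ be an irreducible lattice in the group $G\cong PSL_2(\RR)^r$ acting on $X=\DD^r$. The basic example is the Hilbert modular group of a totally real field of degree $r$. The observer sits at the origin $o$. Since $\Gamma$ may be conjugated, this is an arbitrary point of $X$. For $p\in X$, let $(t_j(p),\theta_j(p))$ be the hyperbolic polar coordinates of the $j$-th component of $p$. The \emph{direction} of $p$ is $(\theta_1(p),\dots,\theta_r(p))$, a point of the Furstenberg boundary $(\RR/2\pi\ZZ)^r$.

Fix positive weights $\lambda_1,\dots,\lambda_r$ with sum $1$, fix a base point $y\in X$, and put
$$B_T=\Big\{p\in X:\ \sum_j t_j(p)^2/\lambda_j\leq T^2\Big\},\qquad \Aa_T=\Gamma y\cap B_T,\qquad N_T=\#\Aa_T .$$
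Thus $B_T$ is a ball for the metric in which the $j$-th factor has curvature $-\lambda_j$. Up to scaling, every invariant Riemannian metric on $X$ is of this form. We ask how the directions of $\Aa_T$ are spaced as $T\to\infty$.

In rank one the answer is known. For lattices, the pair correlation was found by Boca, Popa and Zaharescu \cite{BPZ}, Kelmer and Kontorovich \cite{KK}, and Risager and S\"odergren \cite{RS}. Marklof and Vinogradov \cite{MV} determined all the local statistics. Zhang \cite{Zh} obtained the gap distribution for some Schottky groups, and Lutsko \cite{Lu} treated geometrically finite groups. These limit laws depend on the group, and they differ from those of independent random points. The law in \cite{Zh}, for instance, has no small gaps at all. Directions in Euclidean lattices are not Poisson either \cite{MS}.

In higher rank, Gorodnik and Oh \cite{GO} proved that directions equidistribute. We know of no earlier result on their local statistics. We show that the rank one picture breaks down: the limit does not depend on the group, and it is the Poisson process. Poisson laws for spacings are usually known only for almost every member of a family, as in \cite{RZ}. Explicit examples, such as the slowly growing sequences of \cite{LT}, are rare. The point sets below are explicit and involve no random parameter.

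We need a mild condition on $y$. Write $d_j(p,q)$ for the distance in the $j$-th factor, and $|n|=n_1+\dots+n_r$. We call $y$ \emph{Diophantine} if for every $\epsilon>0$ and all $n\in\NN^r$,
\begin{equation}\label{dio}
\sum_{\substack{q\in\Gamma y\setminus\{y\}\\ d_j(y,q)\leq n_j\ \forall j}}\ \prod_{j=1}^r\big(1+d_j(y,q)^{-3/2}\big)\ll_\epsilon e^{(1+\epsilon)|n|}.
\end{equation}
In particular no $d_j(y,q)$ may vanish. CM points are defined in Sec.~\ref{secdio}. For a Hilbert modular group acting on a product of upper half-planes, $(i,\dots,i)$ is one.

\begin{thm}\label{diothm}
Every CM point is Diophantine, and so is almost every point of $X$.
\end{thm}

Now choose a nonempty set $J\subset\{1,\dots,r\}$ of angles to be observed, and put
$$\Lambda=\sum_{j\in J}\lambda_j,\qquad \beta_j=2\pi N_T^{-\lambda_j/\Lambda}\quad(j\in J).$$
A window with sides $\beta_j$ contains one direction on average. For a random $\vartheta\in(\RR/2\pi\ZZ)^J$, consider the point process on $\RR^J$ given by
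$$\Xi_T=\sum_{p\in\Aa_T}\ \sum_{n\in\ZZ^J}\delta_{\left((\theta_j(p)-\vartheta_j+2\pi n_j)/\beta_j\right)_{j\in J}} .$$
The main result is as follows.

\begin{thm}\label{mainthm}
There is $\kappa=\kappa(\Gamma)>0$ with the following property. Let $y$ be Diophantine, let $\Lambda>1-\kappa$, and let $\vartheta$ have any fixed absolutely continuous law. Then, as $T\to\infty$, $\Xi_T$ converges in distribution to the Poisson process of intensity one on $\RR^J$.
\end{thm}

When all $r$ angles are observed we have $\Lambda=1$, so the theorem applies to every invariant metric. With equal weights, $B_T$ is an ordinary ball and the scaling is isotropic.

\begin{cor}\label{nn}
Let $y$ be Diophantine and $\lambda_1=\dots=\lambda_r$. For $s>0$, consider the points of $\Aa_T$ whose direction lies within $2\pi sN_T^{-1/r}$ of the direction of another point of $\Aa_T$. Their proportion tends to $1-e^{-\omega_rs^r}$, where $\omega_r$ is the volume of the unit ball of $\RR^r$.
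\end{cor}

When one angle is observed, we get gaps on a circle. Let $\Ii$ be an arc of positive length. List the angles $\theta_1(p)$, $p\in\Aa_T$, that lie in $\Ii$, with multiplicity, as $x_1\leq\dots\leq x_n$. The gap distribution function is
$$F_{T,\Ii}(s)=\frac1n\,\#\Big\{i<n:\ \frac{N_T}{2\pi}(x_{i+1}-x_i)\leq s\Big\}.$$

\begin{cor}\label{gap}
Let $y$ be Diophantine and $\lambda_1>1-\kappa$. For every $\Ii$ and every $s>0$,
$$\lim_{T\to\infty}F_{T,\Ii}(s)=1-e^{-s}.$$
\end{cor}

For example, both corollaries apply to $PSL_2(\ZZ[\sqrt2])$ with the observer and the base point at $(i,i)$. Some condition on $y$ is necessary. If $\gamma_0\in\Gamma$ fixes the first component of $y$ but does not fix $y$, then $\gamma y$ and $\gamma\gamma_0y$ always have the same first angle, and a positive proportion of the gaps vanish.

Here is the reason for the change in higher rank. The volume of $B_T$ lies near its boundary, but there each coordinate $t_j$ is spread over a range of size $\sqrt T$. Hence the points seen in one window have very different coordinates $t_j$. Under a suitable unipotent motion, the angle of a point moves with speed about $e^{-2t_j}$. So we can sweep the fastest points across the window while all slower points stay in place. This makes the fastest points independent of the others, and only a second moment estimate is needed to prove it.

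Poisson laws coming from higher rank diagonal actions were obtained for random Euclidean lattices by Dolgopyat and Fayad \cite{DF} and by Bj\"orklund and Gorodnik \cite{BG}. Separation of scales as a source of independence is familiar from \cite{DF} and from lacunary sequences \cite{RZ}. Our windows are long and extremely thin, and we do not use multiple mixing. As in \cite{KK}, we write the number of pairs as the sum of a kernel over the orbit. That kernel is singular where some $d_j$ vanishes, which is why \eqref{dio} appears. We verify \eqref{dio} by a divisor bound of the kind used by Iwaniec and Sarnak \cite{IS}. The main outside tool is the strong spectral gap (Theorem \ref{mixing}).

We do not prove convergence of the higher moments of $\Xi_T$, and we do not treat simple groups such as $SL_3(\RR)$. The restriction on $\Lambda$ is used only in Lemma \ref{transfer}. We expect that it can be removed.

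\medskip
\noindent\textbf{Notation}: We write $t=(t_1,\dots,t_r)$ and $d=(d_1,\dots,d_r)$, and $|\cdot|$ of such a vector is the sum of its entries. For a set, $|\cdot|$ is its length, area or Lebesgue measure. We write $f\ll g$ or $f=O(g)$ for $|f|\leq Cg$, and $f\asymp g$ for $f\ll g\ll f$. Implied constants may depend on $\Gamma$, $y$ and $\lambda$. The symbol $\vol$ refers to the metric in which all factors have curvature $-1$. We put
$$V=\#\mathrm{Stab}_\Gamma(y)\cdot\vol(\Gamma\backslash X),\qquad m=\vol/V .$$
For $E\subset[0,\infty)^r$, $m(E)$ means $m\{p:t(p)\in E\}$. We also regard $B_T$ as a subset of $[0,\infty)^r$.

\medskip
\noindent\textbf{Plan for the paper}: Sec.~\ref{seccount} collects the consequences of mixing that we need. In Sec.~\ref{secdio} we show that CM points are Diophantine and sharpen \eqref{dio}. In Sec.~\ref{secpair} we bound the number of pairs of points in thin boxes. In Sec.~\ref{secgap} we prove Theorem \ref{mainthm} and its corollaries. The appendix deals with almost every base point.

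\section{Counting and Equidistribution Statements}\label{seccount}

Let $dz$ be the invariant probability measure on $\Gamma\backslash G$. The restriction of $L^2_0(\Gamma\backslash G)$ to each simple factor of $G$ has a spectral gap. This is proved in \cite{KS} for cocompact $\Gamma$ and in \cite[Theorem 1.12]{KM} for the other lattices. By \cite[\S3]{KM} it gives the following decay.

\begin{thm}[Kelmer--Sarnak, Kleinbock--Margulis]\label{mixing}
There are $c_0>0$ and $l\in\NN$ such that for all smooth $f_1,f_2$ on $\Gamma\backslash G$ and all $g\in G$,
$$\Big|\int f_1(zg)f_2(z)\,dz-\int f_1\int f_2\Big|\ll e^{-c_0|t(go)|}\,\|f_1\|_l\,\|f_2\|_l ,$$
where $\|\cdot\|_l$ is the $L^2$ Sobolev norm of order $l$.
\end{thm}

The next two lemmas follow by the usual thickening argument \cite{EM}. In both, $c>0$ is a small constant depending only on $c_0$, $l$ and $r$.

\begin{lem}\label{count}
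Fix $x\in X$. Let $R\geq1$ and $\varrho=e^{-cR}$, and let $E\subset[0,\infty)^r$ be a bounded Borel set on which $|t|\geq R$. Let $E^+$ and $E^-$ be the $\varrho$-neighborhood and the $\varrho$-interior of $E$ in $[0,\infty)^r$, for the sup norm. Then
$$(1-O(\varrho))\,m(E^-)\leq\#\{q\in\Gamma y:\ d(x,q)\in E\}\leq(1+O(\varrho))\,m(E^+).$$
\end{lem}
\begin{proof}
Take a smooth probability density $\psi_x$ on $G$, supported where $d_j(go,x)\leq\varrho/2$ for all $j$, with Sobolev norm $\varrho^{-O(1)}$. Define $\psi_y$ likewise, and put
$$I(E)=\sum_{\gamma\in\Gamma}\iint\psi_x(g_1)\psi_y(g_2)\one_E\big(d(g_1o,\gamma g_2o)\big)\,dg_1\,dg_2 .$$
The number of $\gamma$ with $d(x,\gamma y)\in E$ lies between $I(E^-)$ and $I(E^+)$. Substituting $g=g_1^{-1}\gamma g_2$ turns $I(E^\pm)$ into the integral, over $\{g:t(go)\in E^\pm\}$, of a matrix coefficient of the periodizations of $\psi_x$ and $\psi_y$. By Theorem \ref{mixing},
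$$I(E^\pm)=\#\mathrm{Stab}_\Gamma(y)\,m(E^\pm)\big(1+O(\varrho^{-O(1)}e^{-c_0R})\big).$$
For small $c$ the error is $O(\varrho)$.
\end{proof}

Let $k_\vartheta\in G$ rotate the $j$-th factor by $\vartheta_j$, for $j\in J$. Let $a_T\in G$ translate the $j$-th factor by $\lambda_jT$ along the ray $\theta=0$, for $j\in J$. Both act trivially on the other factors.

\begin{lem}\label{equi}
Let $\varphi$ be a smooth probability density on $(\RR/2\pi\ZZ)^J$. For smooth $f$ on $\Gamma\backslash G$,
$$\int f(\Gamma k_\vartheta a_T)\varphi(\vartheta)\,d\vartheta=\int f\,dz+O_\varphi\big(e^{-c\Lambda T}\|f\|_{C^l}\big).$$
\end{lem}
\begin{proof}
Let $Q=\prod Q_j$, where $Q_j$ is the stabilizer of $1\in\partial\DD$ for $j\in J$ and is the whole factor otherwise. The map $(\vartheta,q)\mapsto k_\vartheta q$ is a diffeomorphism onto $G$, and Haar measure is a product in these coordinates. Let $\chi$ be a smooth probability density on $Q$ supported within $\varrho$ of the identity, and set $\psi(k_\vartheta q)=\varphi(\vartheta)\chi(q)$. On the support of $\chi$, the element $a_T^{-1}qa_T$ is within $O(\varrho)$ of the identity. So the left side equals $\int_Gf(\Gamma ga_T)\psi(g)\,dg+O(\varrho\|f\|_{C^1})$. By Theorem \ref{mixing}, this integral is $\int f\,dz+O(\varrho^{-O(1)}e^{-c_0\Lambda T}\|f\|_{C^l})$. Take $\varrho=e^{-c\Lambda T}$.
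\end{proof}

\begin{lem}\label{volume}
We have $N_T\sim m(B_T)\sim c_\lambda T^{(r-1)/2}e^T$ for some $c_\lambda>0$. On $B_T$ we have $|t|\leq T$. The part of $B_T$ where $|t|\geq T-W$ satisfies $|t_j-\lambda_jT|\leq\sqrt{2WT}$ for all $j$. The rest of $B_T$ has relative volume tending to $0$ as $W\to\infty$, uniformly for large $T$.
\end{lem}
\begin{proof}
Write $t=\lambda T+s$ and $w=T-|t|=-\sum s_j$. The inequality defining $B_T$ becomes $\sum s_j^2/\lambda_j\leq2Tw$. So $w\geq0$ and $s_j^2\leq 2Tw$. The slice with a given $w$ has $(r-1)$-dimensional volume $O((Tw)^{(r-1)/2})$. For fixed $w$ this volume is asymptotic to a constant times $(Tw)^{(r-1)/2}$. The density $\prod\sinh t_j$ is at most $2^{-r}e^{T-w}$, and is asymptotic to this for fixed $w$. Dominated convergence gives the statements on volumes.

To count $\Aa_T$, apply Lemma \ref{count} to $E=B_T\cap\{|t|\geq T/2\}$. The sets $E^\pm$ have measure $\sim m(B_T)$, by the volume asymptotic at radii $T\pm O(\varrho)$. By discreteness, only $O(T^re^{T/2})$ orbit points have $|t|<T/2$.
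\end{proof}

\section{Diophantine Base Points}\label{secdio}

By the arithmeticity theorem \cite{Ma}, $\Gamma$ comes from a quaternion algebra $\mathcal B$ over a totally real field $\KK$, split at exactly $r$ real places. More precisely, $\Gamma$ lies in $\mathcal B^\times/\KK^\times$ and is commensurable with the image of the norm one group of an order \cite{Bo}. Using finitely many coset representatives, we can represent every element of $\Gamma$ by an element $\alpha$ of a fixed lattice in $\mathcal B$, with reduced norm $\nu$ in a fixed finite set of totally positive numbers.

Let $\LL\subset\mathcal B$ be a totally imaginary quadratic extension of $\KK$; such subfields always exist. The group $\LL^\times$ has a unique fixed point in $X$. These fixed points are the \emph{CM points}.

\begin{lem}\label{cm}
Let $y$ be a CM point. Then $d_j(y,q)\neq0$ for all $j$ and all $q\in\Gamma y\setminus\{y\}$. For all $R_1,\dots,R_r>0$,
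$$\#\{q\in\Gamma y\setminus\{y\}:\ d_j(y,q)\leq R_j\ \forall j\}\ll_\epsilon e^{\epsilon|R|}\prod_j\sinh^2(R_j/2).$$
In particular, $y$ is Diophantine.
\end{lem}
\begin{proof}
Write $\mathcal B=\LL\oplus\LL\mathbf j$, where $\mathbf j u=\bar u\mathbf j$ for $u\in\LL$ and $\mathbf j^2=b\in\KK^\times$. Then $b$ is positive at the $r$ split places and negative at the other real places. Write $\alpha=u+v\mathbf j$. Both $u$ and $v$ lie in a fixed fractional ideal of $\LL$. The number $\xi=bv\bar v$ lies in a fixed fractional ideal of $\KK$, and $u\bar u=\nu+\xi$.

At the $j$-th split place, in the disk centered at $y_j$, the element $\alpha$ acts by the matrix $\left(\begin{smallmatrix}u&\sqrt b\,v\\ \sqrt b\,\bar v&\bar u\end{smallmatrix}\right)$. Hence
$$\xi^{(j)}=\nu^{(j)}\sinh^2\big(d_j(y,\alpha y)/2\big).$$
At the other real places, $-\nu\leq\xi\leq0$. If $\alpha y\neq y$ then $\xi\neq0$, so no $d_j$ vanishes.

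A fixed fractional ideal has $O(\prod Y_w)$ nonzero elements with $|\xi^{(w)}|\leq Y_w$ at every real place $w$. Indeed, nonzero elements have norm at least some $c'>0$. So either there are none, or the box can be cut into $O(\prod Y_w)$ boxes of volume less than $c'$, each containing at most one element. Thus there are $O(\prod_j\sinh^2(R_j/2))$ choices of $\xi$.

Given $\xi$ and $\nu$, the numbers $u\bar u$ and $v\bar v$ are fixed, nonzero, and of norm $O(e^{|R|})$. By the divisor bound there are $O_\epsilon(e^{\epsilon|R|})$ choices for the ideals $(u)$ and $(v)$. Two generators of an ideal with the same relative norm differ by a root of unity, since $\LL$ is a CM field. This proves the count.

To get \eqref{dio}, place each $d_j$ either in $[1,n_j]$ or in a dyadic interval $[2^{-k-1},2^{-k}]$. In the second case the weight is $O(2^{3k/2})$ and the count has a factor $4^{-k}$. The sum over $k$ converges.
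\end{proof}

With a smaller exponent, the loss $e^{\epsilon|n|}$ in \eqref{dio} disappears.

\begin{lem}\label{sharp}
If $y$ is Diophantine, then for all $n\in\NN^r$,
$$\sum_{\substack{q\in\Gamma y\setminus\{y\}\\ d_j(y,q)\leq n_j\ \forall j}}\ \prod_j\Big(1+\frac1{d_j(y,q)}\Big)\ll e^{|n|}.$$
\end{lem}
\begin{proof}
By summing geometric series, it is enough to treat the terms with $n_j-1\leq d_j\leq n_j$ for all $j$. We may assume $|n|>2r$. If $\min_jd_j<e^{-c|n|}$, then
$$\prod_j(1+d_j^{-1})\ll e^{-c|n|/2}\prod_j(1+d_j^{-3/2}).$$
By \eqref{dio} with $\epsilon=c/2$, these terms contribute $O(e^{|n|})$.

For the other terms, place each $d_j$ with $n_j=1$ in an interval $[2^{-k_j-1},2^{-k_j}]$ with $2^{-k_j}\geq e^{-c|n|}$. Apply Lemma \ref{count} with $x=y$ and $R=|n|-r$, so that $\varrho\ll2^{-k_j}$. The number of terms is $O(e^{|n|}\prod4^{-k_j})$, and each is $O(\prod2^{k_j})$. Now sum over the $k_j$.
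\end{proof}

\section{Counting Pairs}\label{secpair}

Let $\Gamma g$ be a random point of $\Gamma\backslash G$ with law $dz$, and put $\Xx=g^{-1}\Gamma y$. The law of this random subset of $X$ is $G$-invariant. For $\Omega\subset X$ let $\Nn(\Omega)=\#(\Xx\cap\Omega)$. Unfolding gives $\ee\Nn(\Omega)=m(\Omega)$.

Fix $0<\delta\leq1$. Given $h\in[1,\infty)^r$ and arcs $I_1,\dots,I_r$, which may be full circles, the corresponding \emph{box} is
$$B=\prod_jS_j,\qquad S_j=\{t_j\in[h_j,h_j+\delta),\ \theta_j\in I_j\}.$$
For two boxes, let $\Pi(B,B')$ be the expected number of pairs $p\neq q$ in $\Xx$ with $p\in B$ and $q\in B'$. The next lemma holds however thin the boxes are.

\begin{lem}\label{pair}
Let $y$ be Diophantine. Let $B,B'$ be boxes with the same arcs and with radial parameters $h,h'$. Then
\begin{enumerate}
\item $\Pi(B,B')\ll_\delta m(B)m(B')$;
\item $\Pi(B,B')\leq(1+o(1))\,m(B)m(B')$ as $H=\min_j|h_j-h_j'|\to\infty$.
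\end{enumerate}
For fixed $\delta$, both bounds are uniform in the arcs and in $h,h'$.
\end{lem}
\begin{proof}
For $p\in\DD$, let $P_j(p,d)$ be the proportion of the circle of radius $d$ about $p$ that lies in $S_j'$. Put $w_j(d)=\int_{S_j}P_j(p,d)\,dp$, where $dp$ is area. Unfolding gives
\begin{equation}\label{unfold}
\Pi(B,B')=\frac1V\sum_{q\in\Gamma y\setminus\{y\}}\ \prod_jw_j\big(d_j(y,q)\big).
\end{equation}
The function $w_j$ is symmetric in $S_j$ and $S'_j$, because a rotation exchanges any two points of $\DD$. We estimate it in one factor and drop the index $j$. Let $p\in S$ and $q\in S'$ have polar coordinates $(t,\theta)$ and $(t',\theta')$, and let $\phi=\theta'-\theta\in[-\pi,\pi]$. Their distance $d$ satisfies
\begin{equation}\label{cosine}
\cosh d=\cosh(t'-t)+\sinh t\sinh t'\,(1-\cos\phi).
\end{equation}
We claim that there are $a_n\geq0$ with
\begin{equation}\label{mixture}
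w(d)\leq\sum_{n\geq1}a_ne^{-n}\Big(1+\frac1d\Big)\one\{d\leq n\},\qquad\sum_na_n\ll_\delta|S||S'|.
\end{equation}
Inserting this in \eqref{unfold} and applying Lemma \ref{sharp} gives (1).

\emph{Case 1: $|h-h'|\leq2$.} Put $\rho=|I|e^h$, so that $|S'|\asymp_\delta\rho$. We have $e^h|\phi|\leq\rho$. From \eqref{cosine} we get $e^h|\phi|\ll e^{d/2}$, and also $d\leq n_0$ for an integer $n_0=2\log(1+\rho)+O(1)$. Let $\psi$ be the angle at $p$ in the triangle $0pq$. The law of sines gives
$$|\sin\psi|=\frac{|\sin\phi|\sinh t'}{\sinh d}\ll\frac{\min(\rho,e^{d/2})}{\sinh d}.$$
So $P(p,d)$ obeys the same bound, and it vanishes for $d>n_0$. Hence the first inequality in \eqref{mixture} holds with $a_n\ll|S|\min(\rho,e^{n/2})$ for $n\leq n_0$ and $a_n=0$ otherwise. The sum of these $a_n$ is $O(|S|\rho)$, both for $\rho\leq1$ and for $\rho\geq1$.

\emph{Case 2: $|h-h'|>2$.} By symmetry assume $h'>h+2$. Fix $p$ and $\theta'$, and regard $d$ as a function of $t'$. Differentiating \eqref{cosine} gives $\partial_{t'}\cosh d\geq\tanh(t'-t)\cosh d$. Since distance is $1$-Lipschitz,
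\begin{equation}\label{slope}
\tanh(t'-t)\leq\partial_{t'}d\leq1 .
\end{equation}
So $t'\mapsto d$ maps $[h',h'+\delta)$ bijectively onto an interval $D=D(p,\theta')\subset[h'-h-1,\infty)$, whose length lies in $[\delta/2,\delta]$. Inside $S'$, the circle of radius $d$ about $p$ is a graph over $\theta'$, with length element $\sinh t'\,d\theta'/\partial_{t'}d$. Therefore
\begin{equation}\label{graph}
w(d)=\int_S\int_I\frac{\sinh t'}{2\pi\sinh d\cdot\partial_{t'}d}\,\one_{D(p,\theta')}(d)\,d\theta'\,dp .
\end{equation}
With $n=\lceil\sup D\rceil$, the integrand is $O(e^{h'}e^{-n}\one\{d\leq n\})$. Since $|I|e^{h'}\ll_\delta|S'|$, this proves \eqref{mixture}, and hence (1).

For (2), every factor is in Case 2. By \eqref{slope}, the fraction in \eqref{graph} is constant on $D$ up to a factor $1+O(e^{-2H})$. We may thus replace it by its average for the measure $2\pi\sinh d\,dd$ on $D$. Writing $A(D)$ for the mass of that measure, we get
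$$w(d)\leq\big(1+O(e^{-2H})\big)\,\frac{|S'|}{|I|}\int_S\int_I\frac{\one_{D(p,\theta')}(d)}{A(D(p,\theta'))}\,d\theta'\,dp .$$
Take one such interval $D_j$ in each factor. By Lemma \ref{count}, the number of $q\in\Gamma y$ with $d(y,q)\in\prod D_j$ is at most $(1+o(1))V^{-1}\prod A(D_j)$, uniformly as $H\to\infty$. Substituting in \eqref{unfold} gives (2).
\end{proof}

\section{Analyzing the Void Probabilities}\label{secgap}

Let $U\subset\RR^J$ be a finite disjoint union of bounded half-open rectangles. We will show that $\pp(\Xi_T(U)=0)\to e^{-|U|}$. Fix $0<\eta<1$ and an integer $M>2|U|$. We let $T\to\infty$ first, then $M\to\infty$, and then $\eta\to0$. Unless we say otherwise, implied constants in this section may depend on $U$, $\eta$ and $M$.

For $h\in\delta\ZZ^r$ put $Q_h=h+[0,\delta)^r$ and $\mu(h)=m(Q_h)/N_T$. Let $\Hh_0$ be the set of $h$ with $Q_h\subset B_T\cap\{|t|\geq T-W\}$. These cubes cover $B_{T-O(\delta)}\cap\{|t|\geq T-W+r\delta\}$. So by Lemma \ref{volume} we can fix $W$ and $\delta\leq\eta$, depending only on $\eta$, such that for large $T$
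$$1-\eta\leq\mu(\Hh_0)\leq1+o(1).$$
On $\Hh_0$ we have $h_j=\lambda_jT+O(\sqrt T)$, $|h|=T+O(1)$ and $\mu(h)\asymp T^{-(r-1)/2}$. Once one coordinate of $h$ is fixed, there are $O(T^{(r-2)/2})$ choices for the others. Hence for every $j$, $z\in\RR$ and $H\geq1$,
\begin{equation}\label{spread}
\mu\{h\in\Hh_0:\ |h_j-z|\leq H\}\ll H/\sqrt T .
\end{equation}
This is the property that fails in rank one.

Define the \emph{speed} of $h$ by
$$v(h)=\max_{j\in J}\,(-h_j-\log\beta_j).$$
The sum of the terms in this maximum is at least $\log N_T-T-O(1)$. So $v(h)\geq0$ for large $T$. By \eqref{spread}, the $h$ with speed in a given interval of length $H\geq 1$ have mass $O(H/\sqrt T)$. We can therefore choose $0=z_0<z_1<\dots<z_M=\infty$ so that each range $z_{i-1}\leq v<z_i$ has mass at most $2/M$. Put
$$\Delta=T^{1/4},\qquad\Hh_i=\{h\in\Hh_0:\ z_{i-1}+\Delta\leq v(h)<z_i\}\qquad(1\leq i\leq M).$$
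The $h\in\Hh_0$ lying in no $\Hh_i$ have mass $o(1)$.

For a bounded set $U'\subset\RR^J$, put
$$B(h,U')=\{p:\ t(p)\in Q_h,\ (\theta_j(p)/\beta_j)_{j\in J}\in U'\},$$
with angles taken in $[-\pi,\pi)$. For large $T$ this set has measure $\mu(h)|U'|$, and it is a box when $U'$ is a rectangle. Finally put
$$\Omega_i=\bigcup_{h\in\Hh_i}B(h,U),\qquad m_i=m(\Omega_i)=|U|\mu(\Hh_i),\qquad\Omega=\bigcup_{i=1}^M\Omega_i .$$
Let $\Phi_i$ be the indicator of the event that $\Xx$ misses $\Omega_1\cup\dots\cup\Omega_i$, with $\Phi_0=1$. The next lemma is the heart of the proof.

\begin{lem}\label{sweep}
For $1\leq i\leq M$,
$$\big|\ee[\Phi_{i-1}\Nn(\Omega_i)]-m_i\,\ee\Phi_{i-1}\big|\leq4\delta m_i+o(1).$$
\end{lem}
\begin{proof}
Both terms on the left are additive in $\Omega_i$. We split $U$ into its rectangles, and we split $\Hh_i$ according to the first index at which the maximum defining $v(h)$ is attained. So we may replace $\Omega_i$ by
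$$\Omega'=\bigcup_{h\in\Hh'}B_h,\qquad B_h=B(h,U'),$$
where $U'$ is a rectangle, $\Hh'\subset\Hh_i$, and $v(h)=-h_j-\log\beta_j$ on $\Hh'$ for one fixed $j\in J$. Write $\beta=\beta_j$, $L=e^{\Delta/4}$ and $\Omega_<=\Omega_1\cup\dots\cup\Omega_{i-1}$. For $h\in\Hh'$, the definition of the sets $\Hh_i$ gives
\begin{equation}\label{scales}
\beta e^{h_j}\leq L^{-4},\qquad\text{and}\qquad t_j\geq h_j+\Delta\ \text{ on }\Omega_< .
\end{equation}

\emph{Step 1: the motion.} In polar coordinates on the $j$-th factor, the vector field
$$\sin\theta\,\partial_t+(\coth t\cos\theta-1)\,\partial_\theta$$
is the difference of an infinitesimal translation and an infinitesimal rotation. Its flow $g_\sigma$ is thus a one-parameter subgroup of $G$. For $t\geq1$, its trajectories satisfy
$$|\dot t|\leq|\theta|,\qquad\dot\theta=2e^{-2t}\big(1+O(e^{-2t})\big)+O(\theta^2).$$
Fix $h\in\Hh'$ and put $\sigma_h=\frac12L\beta e^{2h_j}$. Start at a point with $t\geq h_j$ and $\theta=O(\beta)$, and flow for a time $0\leq\sigma\leq\sigma_h$. As long as $|\theta|\leq2L\beta$, the coordinate $t$ changes by at most $2L\beta\sigma_h\leq L^{-6}$. The term $O(\theta^2)$ contributes $O(L^2\beta^2\sigma_h)=O(\beta L^{-5})$ to the angle. Also $e^{-2h_j}\leq L^{-6}$, since $h_j\gg T$. Hence
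\begin{equation}\label{flow}
t(\sigma)=t+O(L^{-6}),\qquad\theta(\sigma)=\theta+2\sigma e^{-2t}+O(\beta L^{-5}).
\end{equation}
Since $2\sigma e^{-2t}\leq L\beta$, the condition $|\theta|\leq2L\beta$ does persist up to time $\sigma_h$.

\emph{Step 2: the slower points stay in place.} On $\Omega_<$ we have $2\sigma e^{-2t}\leq\beta L^{-7}$, by \eqref{scales}. So $g_\sigma$ maps each box of $\Omega_<$ into an enlargement of that box whose measure is larger by a factor $1+O(L^{-5})$. As $g_\sigma$ preserves $m$, we get $m(\Omega_<\triangle g_\sigma\Omega_<)\ll L^{-5}$. The indicator of the event that $\Xx$ misses $g_\sigma\Omega_<$ therefore differs from $\Phi_{i-1}$ with probability $O(L^{-5})$. By Lemma \ref{pair}(1), $\ee\Nn(B_h)^2\ll1$. The invariance of the law of $\Xx$ and the Cauchy--Schwarz inequality now give
$$\ee[\Phi_{i-1}\Nn(B_h)]=\ee[\Phi_{i-1}\Nn(g_\sigma B_h)]+O(L^{-5/2}).$$
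Averaging over $\sigma$, we obtain
\begin{equation}\label{averaged}
\ee[\Phi_{i-1}\Nn(B_h)]=\ee\Big[\Phi_{i-1}\sum_{p\in\Xx}f_h(p)\Big]+O(L^{-5/2}),\qquad f_h=\frac1{\sigma_h}\int_0^{\sigma_h}\one_{g_\sigma B_h}\,d\sigma .
\end{equation}

\emph{Step 3: the faster points are spread out.} Let $b$ be the length of the $j$-th side of $U'$. Let $B_h^*$ be the box obtained from $B_h$ by replacing its $j$-th arc with $[0,L\beta]$. By \eqref{flow}, $g_\sigma B_h$ agrees with the image of $B_h$ under the shear $\theta_j\mapsto\theta_j+2\sigma e^{-2t_j}$, up to a set of measure $O(L^{-5}m(B_h))$. For fixed $t_j$ and uniform $\sigma$, the shift is uniform on $[0,L\beta e^{-2(t_j-h_j)}]$. This density is within $4\delta$ in $L^1$ of the uniform density on $[0,L\beta]$. Adding the initial angle, which is $O(\beta)$, changes it by $O(1/L)$ in $L^1$. Thus
$$\int\Big|f_h-\frac bL\one_{B_h^*}\Big|\,dm\leq\big(4\delta+O(1/L)\big)\,m(B_h).$$
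We sum \eqref{averaged} over $h\in\Hh'$. There are $O(T^{(r-1)/2})$ terms, and $L$ grows faster than any power of $T$. So
\begin{equation}\label{reduced}
\big|\ee[\Phi_{i-1}\Nn(\Omega')]-\ee[\Phi_{i-1}Y]\big|\leq4\delta\,m(\Omega')+o(1),\qquad Y=\frac bL\sum_{h\in\Hh'}\Nn(B_h^*).
\end{equation}

\emph{Step 4: $Y$ is almost constant.} We have $\frac bLm(B_h^*)=m(B_h)$. Hence $\ee Y=m(\Omega')$ and
$$\ee Y^2=\frac bL\,m(\Omega')+\frac{b^2}{L^2}\sum_{h,h'\in\Hh'}\Pi(B_h^*,B_{h'}^*).$$
All the boxes $B_h^*$ have the same arcs. By Lemma \ref{pair}(2), the pairs with $\min_k|h_k-h'_k|\geq\Delta$ contribute at most $(1+o(1))m(\Omega')^2$. By Lemma \ref{pair}(1) and \eqref{spread}, the other pairs contribute $O(\Delta/\sqrt T)$. So the variance of $Y$ tends to $0$, and $\ee[\Phi_{i-1}Y]=m(\Omega')\,\ee\Phi_{i-1}+o(1)$. With \eqref{reduced}, this proves the lemma.
\end{proof}

\begin{lem}\label{void}
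There is a constant $C$, independent of $M$, such that
$$\limsup_{T\to\infty}\big|\pp(\Xx\cap\Omega=\emptyset)-e^{-|U|}\big|\leq5\eta|U|+C/M .$$
\end{lem}
\begin{proof}
Write $\Nn_i=\Nn(\Omega_i)$. Then $|\Phi_i-\Phi_{i-1}(1-\Nn_i)|\leq\Nn_i(\Nn_i-1)$. Enclose $U$ in a cube and apply Lemma \ref{pair}(1). This gives $\ee[\Nn_i(\Nn_i-1)]\leq C_1\mu(\Hh_i)^2\leq4C_1/M^2$, with $C_1$ independent of $M$. By Lemma \ref{sweep},
$$|\ee\Phi_i-(1-m_i)\,\ee\Phi_{i-1}|\leq4\delta m_i+4C_1/M^2+o(1).$$
Here $0\leq m_i\leq2|U|/M<1$, and $|1-m_i-e^{-m_i}|\leq m_i^2$. Iterating, we get
$$\Big|\ee\Phi_M-\exp\Big(-\sum_im_i\Big)\Big|\leq4\delta\sum_im_i+\frac{4C_1+4|U|^2}M+o(1).$$
Finally, $\delta\leq\eta$ and $\big|\sum_im_i-|U|\big|\leq\eta|U|+o(1)$.
\end{proof}

We now return from the random set $\Xx$ to the fixed observer. With $c$ and $l$ as in Lemma \ref{equi}, put $\kappa=\min(1/2,\,c/6l)$.

\begin{lem}\label{transfer}
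Suppose that $\Lambda>1-\kappa$ and that $\vartheta$ has a smooth density. Then
$$\pp(\Gamma y\cap k_\vartheta\Omega=\emptyset)=\pp(\Xx\cap\Omega=\emptyset)+o(1).$$
\end{lem}
\begin{proof}
Put $Z=e^{\kappa T}$. For $j\in J$, Lemma \ref{volume} gives
$$e^{-(1-\Lambda)T}T^{-O(1)}\ll\beta_je^{\lambda_jT}\ll1 .$$
For $j\notin J$ we have $\lambda_j\leq1-\Lambda$. Since $1-\Lambda<\kappa$, two things follow for large $T$. First, every box of $\Omega$ has all its sides of hyperbolic length at least $1/Z$. Second, $t_j\leq\log Z$ on $a_T^{-1}\Omega$ for every $j$; for $j\in J$ we even have $t_j\ll\sqrt T$ there.

An element $g_0\in G$ within $Z^{-3}$ of the identity moves a point with all $t_j\leq\log Z$ by $O(Z^{-2})$. Let $\Omega^+$ and $\Omega^-$ be obtained by enlarging and shrinking each box of $\Omega$ by a large constant times $Z^{-2}$. Then $m(\Omega^+\setminus\Omega^-)\ll1/Z$, and for all such $g_0$,
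$$g_0a_T^{-1}\Omega^-\subset a_T^{-1}\Omega\subset g_0a_T^{-1}\Omega^+ .$$
Let $\chi$ be a smooth probability density on $G$ at scale $Z^{-3}$, supported on such $g_0$. Define
$$f^\pm(\Gamma g)=\int\one\{\Gamma y\cap gg_0a_T^{-1}\Omega^\pm=\emptyset\}\,\chi(g_0)\,dg_0 .$$
Then $\|f^\pm\|_{C^l}\ll Z^{3l}$ and
$$f^+(\Gamma k_\vartheta a_T)\leq\one\{\Gamma y\cap k_\vartheta\Omega=\emptyset\}\leq f^-(\Gamma k_\vartheta a_T).$$
Moreover $\int f^\pm dz=\pp(\Xx\cap\Omega^\pm=\emptyset)=\pp(\Xx\cap\Omega=\emptyset)+O(1/Z)$. Apply Lemma \ref{equi} to $f^\pm$. The error $O(e^{-c\Lambda T}Z^{3l})$ tends to $0$, because $\Lambda>1/2$ and $3l\kappa\leq c/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose first that $\vartheta$ has a smooth density $\varphi$. Call $p\in\Aa_T$ \emph{discarded} if $t(p)$ lies in no $Q_h$ with $h\in\Hh_1\cup\dots\cup\Hh_M$. Applying Lemma \ref{count} to each $Q_h$, we see that at most $(\eta+o(1))N_T$ points are discarded. The events $\Xi_T(U)=0$ and $\Gamma y\cap k_\vartheta\Omega=\emptyset$ differ only if a discarded point contributes to $\Xi_T(U)$. Any given point contributes with probability at most $(2\pi)^r\|\varphi\|_\infty|U|/N_T$. So Lemmas \ref{void} and \ref{transfer} give
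$$\limsup_{T\to\infty}\big|\pp(\Xi_T(U)=0)-e^{-|U|}\big|\leq\big(5+(2\pi)^r\|\varphi\|_\infty\big)\eta|U|+C/M .$$
Letting $M\to\infty$ and then $\eta\to0$, we obtain
\begin{equation}\label{voidlimit}
\pp(\Xi_T(U)=0)\longrightarrow e^{-|U|}.
\end{equation}

If $\vartheta$ is uniform, then also $\ee\,\Xi_T(U)=|U|$. Convergence of void probabilities and of means on finite unions of rectangles implies convergence in distribution to the Poisson process \cite[Proposition 16.17]{Ka}.

For a general smooth $\varphi$, the law of $\Xi_T$ is bounded by a constant times its law for uniform $\vartheta$. So it is tight, and each limit point is absolutely continuous with respect to the Poisson law. Such a limit is a simple point process with the void probabilities \eqref{voidlimit}. A simple point process is determined by its void probabilities \cite[Theorem 12.8]{Ka}, so the limit is Poisson. Finally, every absolutely continuous law is a limit of smooth ones in total variation.
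\end{proof}

\begin{proof}[Proof of Corollary \ref{nn}]
Take $J=\{1,\dots,r\}$ and $\vartheta$ uniform. Let $R_T$ be the number of points of $\Xi_T$ in $[0,1]^r$ that have no other point of $\Xi_T$ within distance $s$. The proportion in the corollary equals $1-\ee R_T$. The functional $R_T$ is continuous at almost every Poisson configuration. It is bounded by $\Xi_T([0,1]^r)$, which is uniformly integrable because it converges in law and has the same mean as its limit. Hence $\ee R_T$ tends to its Poisson value $e^{-\omega_rs^r}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Take $J=\{1\}$ and $\vartheta$ uniform on $\Ii$, and put $n^*=N_T|\Ii|/2\pi$. The points $x_i$ cut $\Ii$ into $n+1$ intervals. Let $s_0,\dots,s_n$ be their lengths multiplied by $N_T/2\pi$. For $s>0$, Theorem \ref{mainthm} gives
$$\frac1{n^*}\sum_i\max(s_i-s,0)=\pp\big(\Xi_T([0,s))=0\big)+O(s/n^*)\longrightarrow e^{-s}.$$
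The left side is convex in $s$, so its derivative converges as well. That is,
$$\#\{i:\ s_i>s\}/n^*\longrightarrow e^{-s}.$$
Letting $s\to0$ shows that $\liminf n/n^*\geq1$. The same holds for the complementary arc, and the two counts add up to $N_T$. Hence $n\sim n^*$, and $F_{T,\Ii}(s)\to1-e^{-s}$.
\end{proof}

\appendix
\section{A Random Base Point}

We complete the proof of Theorem \ref{diothm} by deducing the statement for almost every point from Lemma \ref{cm}. We use the upper half-plane model. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\RR)$, put $P_g(z)=cz^2+(d-a)z-b$. This polynomial is zero only if $g=\pm1$, and
\begin{equation}\label{displacement}
\sinh\big(\operatorname{dist}(z,gz)/2\big)=\frac{|P_g(z)|}{2\operatorname{Im}z}.
\end{equation}
Let $\mathcal U$ be a compact subset of the upper half-plane. A nonzero real polynomial $P$ of degree at most $2$ has no double root in $\mathcal U$. By compactness, $|P|+|P'|\gg\|P\|$ on $\mathcal U$, where $\|P\|$ is the largest absolute value of a coefficient. Since $P$ is at most two-to-one when it is not constant, the set where $|P|\leq x\|P\|$ meets $\mathcal U$ in area $O(x^2)$. Hence $\int_{\mathcal U}|P|^{-3/2}\ll\|P\|^{-3/2}$. By \eqref{displacement},
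\begin{equation}\label{integrated}
\int_{\mathcal U}\big(1+\operatorname{dist}(z,gz)^{-3/2}\big)\,dz\ll1+\|P_g\|^{-3/2}.
\end{equation}

Fix a CM point $y^0$, and let $\Sigma_n(y)$ be the left side of \eqref{dio}. For $y\in\mathcal U^r$, the inequality $d_j(y,\gamma y)\leq n_j$ implies $d_j(y^0,\gamma y^0)\leq n_j+O(1)$. So \eqref{integrated} gives
$$\int_{\mathcal U^r}\Sigma_n(y)\,dy\ll\sum_{\substack{\gamma\neq1\\ d_j(y^0,\gamma y^0)\leq n_j+O(1)\ \forall j}}\ \prod_j\big(1+\|P_{\gamma_j}\|^{-3/2}\big).$$
Every component of an element $\gamma\neq1$ is nontrivial, because $\Gamma\subset\mathcal B^\times/\KK^\times$. The finitely many $\gamma$ that fix $y^0$ therefore contribute $O(1)$. For the others, \eqref{displacement} gives $\|P_{\gamma_j}\|\gg d_j(y^0,\gamma y^0)$. Since $y^0$ is Diophantine, the integral is $O_\epsilon(e^{(1+\epsilon)|n|})$.

It follows that $\sum_ne^{-(1+2\epsilon)|n|}\Sigma_n(y)$ is finite for almost every $y\in\mathcal U^r$. Taking a sequence $\epsilon\to0$ and exhausting the half-plane by compact sets, we conclude that almost every $y$ is Diophantine. \qed

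\end{document}
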